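\documentclass[10pt,twoside,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\E}{{\mathcal E}}

\title[Riesz kernels, Wolff energies and reflectionless measures]{A positivity property of signed Riesz kernels and its relations to Wolff energies and reflectionless measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that composing the signed Riesz kernels of homogeneities $-s$ and $-t$ against a positive measure gives a positive potential, in every ambient dimension, when $t<(s-3)/2$. The ratio $1/2$ is asymptotically sharp. For every $s>3$ we deduce that the $L^2(\mu)$ norm of the $s$-Riesz transform of $\mu$ controls the terms of the dyadic Wolff energy in $\ell^q$, with an exponent $q$ that tends to $2$ as $s\to\infty$. We also deduce that a non-zero reflectionless measure has infinite Wolff energy. No assumption on the codimension is needed. The exponent $q=1$, which would give the Mateu--Prat--Verdera conjecture, is not reached.
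\end{abstract}
\maketitle

\section{Introduction and statement of the results}

This paper is concerned with lower bounds for the singular integrals given by the Riesz kernels $K_s(x)=x/|x|^{s+1}$ in $\R^d$. All measures are positive Radon measures. For a compactly supported measure $\mu$ we write
$$R_{s,\varepsilon}\mu(x)=\int_{|x-y|>\varepsilon}K_s(x-y)\,d\mu(y),\qquad \|R_s\mu\|_p=\sup_{\varepsilon>0}\|R_{s,\varepsilon}\mu\|_{L^p(\mu)}.$$
The Wolff energy of $\mu$ is
\begin{equation*}
\W_s(\mu)=\int\!\!\int_0^\infty\Big(\frac{\mu(B(x,r))}{r^s}\Big)^2\frac{dr}{r}\,d\mu(x)\approx\sum_Q w_Q,\qquad w_Q=\frac{\mu(Q)^3}{\ell(Q)^{2s}},
\end{equation*}
where $Q$ runs over the dyadic cubes and $\ell(Q)$ is the side length.

Mateu, Prat and Verdera \cite{mpv} proved that for $0<s<1$ the capacity associated with $K_s$ is comparable to the capacity $C_{\frac23(d-s),\frac32}$ of non-linear potential theory. Chousionis and Prat \cite{cp} obtained the same conclusion in the plane for the kernels $(x_i^{2n-1}/|x|^{2n-1+s})_i$, and recorded the case of a general non-integer $s\in(0,d)$ as open. For the Riesz kernel this is known as the Mateu--Prat--Verdera conjecture. The estimate one would like to have is
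\begin{equation}\label{conj}
\sum_Q w_Q\le C\,\|R_s\mu\|_2^2 .
\end{equation}

The proofs in \cite{mpv} and \cite{cp} follow Melnikov \cite{me}: the symmetrization of the kernel over three points is non-negative. Farag \cite{fa} showed that this method breaks down for the higher dimensional Riesz kernels. Jaye, Nazarov, Reguera and Tolsa \cite{jnrt} proved the conjecture for $d-1<s<d$, after the special cases treated in \cite{to} and \cite{rt}. They reduce it to the non-existence of certain reflectionless measures, and exclude these with a maximum principle which is not available for $s<d-1$. For integer $s$ and Ahlfors--David regular measures, the David--Semmes problem in higher codimension is settled in the recent preprint \cite{oa}. That result gives no information on \eqref{conj}, where the densities are arbitrary.

We have not been able to prove \eqref{conj}, and we do not identify the capacity for any new value of $s$. We prove a different positivity property of the Riesz kernels, which holds for large $s$ and in every codimension, and we derive from it a weaker form of \eqref{conj} with the same scaling.

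Let $s>2$ and $0\le t<s-2$. For a compactly supported $\mu$ and $z\in\R^d$ put
\begin{align*}
V^\mu_{s,t}(z)&=\iint\frac{d\mu(x)\,d\mu(y)}{|x-z|^{t+1}\,|x-y|^{s-1}},\\
P^\mu_{s,t}(z)&=\lim_{\varepsilon\to0}\int K_t(x-z)\cdot R_{s,\varepsilon}\mu(x)\,d\mu(x).
\end{align*}
The first potential is built from positive kernels and the second from signed ones. We call $t$ \emph{admissible} for $s$ if there is $c=c(s,t)>0$ such that $P^\mu_{s,t}(z)\ge c\,V^\mu_{s,t}(z)$ for all $d$, $\mu$ and $z$ with $V^\mu_{s,t}(z)<\infty$. We denote by $t_s$ the supremum of the admissible $t\in[0,s-2)$.

\begin{teo}\label{main}
Let $s>2$ and $0\le t<s-2$. If $V^\mu_{s,t}(z)<\infty$, then the limit defining $P^\mu_{s,t}(z)$ exists and
\begin{equation}\label{mainineq}
\frac{s-3-2t}{2(s-1)}\;V^\mu_{s,t}(z)\le P^\mu_{s,t}(z)\le\frac12\,V^\mu_{s,t}(z).
\end{equation}
For $t\le3$ the numerator $s-3-2t$ can be replaced by $s-2-t$. Moreover,
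$$t_s>\frac s3\quad\text{for every } s>3,\qquad\text{and}\qquad\lim_{s\to\infty}\frac{t_s}{s}=\frac12 .$$
\end{teo}

The exponent $t=s/3$ is the one that scales like \eqref{conj}. Because $t_s$ exceeds it, we obtain the following.

\begin{teo}\label{wolff}
Let $s>3$ and let $\mu$ be a compactly supported measure in $\R^d$ without atoms.
\begin{enumerate}
\item If $1<p<(s+t_s)/(s-t_s)$, and in particular if $p=2$, then for every ball
$$\mu(B(z,r))^{p+1}\le C(s,p)\,r^{sp}\,\|R_s\mu\|_p^p .$$
\item If $q>q_s:=\max\big\{2,\,(2t_s+2)/(3t_s-s)\big\}$, then
$$\Big(\sum_Q w_Q^{\,q}\Big)^{1/q}\le C(s,q,d)\,\|R_s\mu\|_2^2 .$$
\end{enumerate}
\end{teo}

For $s>9$ one has $q_s\le 2(s-1)/(s-9)$, so $q_s\to2$. No growth or doubling condition is imposed on $\mu$, and $s$ may be an integer. The power of $r$ in (1) is the only one compatible with dilations.

Statement (1) also bears on the maximum principle for the Riesz transform studied by Eiderman and Nazarov \cite{en}. Suppose that $\mu$ is supported in the unit ball and $\|R_s\mu\|_\infty\le1$. A maximum principle would give $\mu(B(z,r))\le Cr^s$. The total mass of $\mu$ is bounded by \eqref{virial} below, so (1) gives $\mu(B(z,r))\le Cr^\gamma$ for $r\le1$ and every $\gamma<(s+t_s)/2$. This includes all $\gamma<3(s-1)/4$.

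Our last result concerns reflectionless measures, that is, measures whose Riesz transform is constant on the support in a weak sense. The definition is recalled in Section \ref{secrefl}.

\begin{teo}\label{liouville}
Let $s>3$ and let $\mu$ be a reflectionless measure for $K_s$ in $\R^d$, with $\mu(B(x,r))\le Cr^s$ for all $x$ and $r$. Then $\mu=0$ if either of the following holds.
\begin{enumerate}
\item For some $t<t_s$,
$$\iint\frac{d\mu(x)\,d\mu(y)}{(1+|x|)^{t+1}|x-y|^{s-1}}<\infty .$$
\item For some $0\le\kappa<(3t_s-s)/2$, we have $\W_s(\mu\lfloor B(0,R))=O(R^\kappa)$ as $R\to\infty$.
\end{enumerate}
In particular, a non-zero reflectionless measure has infinite Wolff energy.
\end{teo}

Reflectionless measures with bounded Riesz transform were excluded by Prat and Tolsa \cite{pt} for $s<1$, and by Jaye and Nazarov \cite{jn} for $d-1<s<d$. In arbitrary codimension the closest earlier result that we know is the argument of \cite[Section 10]{jn}, which excludes those with $\iint|x-y|^{1-s}d\mu\,d\mu<\infty$. This is condition (1) without the weight. A variant of that argument for integer $s$ appears in \cite{cll}.

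The paper is organized as follows. Section \ref{secsketch} describes the idea behind Theorem \ref{main}. Section \ref{secsym} states the symmetrization inequalities and deduces that theorem from them; their proofs are in the Appendix. The two parts of Theorem \ref{wolff} are proved in Sections \ref{secgrowth} and \ref{secwolff}, and Theorem \ref{liouville} in Section \ref{secrefl}.

\section{Sketch of the proof of Theorem \ref{main}}\label{secsketch}

\noindent{\bf First step.} We take $z=0$ and symmetrize in two points. Then $2P^\mu_{s,t}(0)$ is the integral against $\mu\times\mu$ of
\begin{equation}\label{kernel}
\big(K_t(x)-K_t(y)\big)\cdot K_s(x-y).
\end{equation}
Virial identities of this kind are standard: see \cite{jnrt} for the linear vector field, and \cite{mw} for a recent use of localized fields. The kernel \eqref{kernel} changes sign as soon as $t>0$. We expand it in powers of $\cos^2(\vartheta/2)$, where $\vartheta$ is the angle between $x$ and $y$. These powers are both non-negative and positive definite. The problem is thereby reduced to an inequality for measures on the line which are positive and have a non-negative Fourier transform. The joint use of these two kinds of positivity is familiar from Delsarte's method \cite{dgs}.

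\medskip
\noindent{\bf Second step.} The inequality on the line bounds a logarithmic derivative. Positive definiteness gives an upper bound for a family of translates, and Jensen's inequality, which uses the positivity of the measure, turns it into a bound for the derivative. This is modelled on Hamilton's estimate $t|\nabla\log u|^2\le\log(\sup u/u)$ for bounded positive solutions of the heat equation \cite{ha}. For $t\le3$ we show directly that \eqref{kernel} is positive definite.

\section{Symmetrization of the kernels}\label{secsym}

From now on we write $A=s-1$ and $b=t+1$. The condition $0\le t<s-2$ becomes $1\le b<A$. For any measure $\mu$, not necessarily finite, define
\begin{align*}
\I_b(\mu)&=\iint\frac{|x|^{-b}+|y|^{-b}}{2\,|x-y|^{A}}\,d\mu(x)\,d\mu(y),\\
\J_b(\mu)&=\iint\frac{(|x|^{-b}-|y|^{-b})(|y|^2-|x|^2)}{2\,|x-y|^{A+2}}\,d\mu(x)\,d\mu(y).
\end{align*}
Both integrands are non-negative. If $\I_b(\mu)<\infty$, then $\mu$ has no atoms, so the origin and the diagonal can be ignored.

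\begin{prop}\label{positivity}
Let $1\le b<A$ and let $\mu$ be a measure in $\R^d$ with $\I_b(\mu)<\infty$.
\begin{enumerate}
\item[(i)] $\J_b(\mu)\le\frac{2b}{A}\,\I_b(\mu)$.
\item[(ii)] If $b\le4$, then $\J_b(\mu)\le\frac{b}{A}\,\I_b(\mu)$.
\item[(iii)] If $A>4$, there are $b\in(4,A)$ and $\theta<1$, depending only on $A$, for which $\J_b(\mu)\le\theta\,\I_b(\mu)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{sharp}
For each $\delta>0$ there is $A_0$ with the following property. If $A\ge A_0$ and $(\frac12+\delta)A\le b<A$, then in some dimension $d$ there is a compactly supported measure with $\I_b(\mu)<\J_b(\mu)<\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $z=0$ and $\mu\neq0$. Then $V^\mu_{s,t}(0)=\I_b(\mu)$. Since this is finite and the support is compact, $|x|^{-b}$ and $K_t$ are $\mu$-integrable. From $2x\cdot(x-y)=|x-y|^2+|x|^2-|y|^2$ we get
\begin{equation}\label{identity}
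\begin{split}
\big(K_t(x)-K_t(y)\big)\cdot(x-y)&=\tfrac12(|x|^{-b}+|y|^{-b})|x-y|^2\\
&\quad-\tfrac12(|x|^{-b}-|y|^{-b})(|y|^2-|x|^2).
\end{split}
\end{equation}
By Proposition \ref{positivity}(i), $\J_b(\mu)$ is finite. Antisymmetry of $K_s$ and dominated convergence now show that the limit exists and that
\begin{equation}\label{PIJ}
2P^\mu_{s,t}(0)=\I_b(\mu)-\J_b(\mu).
\end{equation}
Parts (i) and (ii) give \eqref{mainineq} and its improvement for $t\le3$.

For $3<s\le5$, part (ii) gives $t_s=s-2>s/3$. For $5<s\le9$, part (iii) gives $t_s>3\ge s/3$. For $s>9$, part (i) gives $t_s\ge(s-3)/2>s/3$. Finally, $t\ge(\frac12+\delta)s$ implies $b\ge(\frac12+\delta)A$. By Proposition \ref{sharp} no such $t$ is admissible when $s$ is large. Hence $t_s/s\to1/2$.
\end{proof}

By \eqref{PIJ} and monotone convergence, if $t$ is admissible then there is $\theta<1$ such that
\begin{equation}\label{admissible}
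\J_{t+1}(\mu)\le\theta\,\I_{t+1}(\mu)
\end{equation}
for all $\mu$ with $\I_{t+1}(\mu)<\infty$, compactly supported or not.

\section{Growth conditions}\label{secgrowth}

For a Borel set $F$ write $\E(F)=\iint_{F\times F}|x-y|^{1-s}\,d\mu(x)\,d\mu(y)$.

\begin{lemma}\label{local}
Let $1<p<\infty$ and let $\mu$ be compactly supported, without atoms, and such that $\|R_s\mu\|_p<\infty$. There is a function $f\ge0$ with $\|f\|_{L^p(\mu)}\le\|R_s\mu\|_p$ such that, for every admissible $t$ and every ball,
\begin{equation}\label{localineq}
r^{-t-1}\,\E(B(z,r))\le C(s,t)\int\frac{f(x)}{(r+|x-z|)^{t}}\,d\mu(x).
\end{equation}
\end{lemma}

\begin{proof}
By antisymmetry,
\begin{equation}\label{virial}
\iint_{|x-y|>\varepsilon}|x-y|^{1-s}\,d\mu(x)\,d\mu(y)=2\int x\cdot R_{s,\varepsilon}\mu(x)\,d\mu(x).
\end{equation}
As $\mu$ has no atoms, it follows that $\E(\R^d)<\infty$. Let $F$ be a weak limit in $L^p(\mu)$ of $R_{s,\varepsilon}\mu$ along a sequence $\varepsilon\to0$, and put $f=|F|$.

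Admissibility does not depend on the dimension. We may therefore view $\mu$ as a measure on $\R^d\times\{0\}\subset\R^{d+1}$ and use the point $z'=(z,r)$. We have
$$(2r)^{-t-1}\E(B(z,r))\le V^\mu_{s,t}(z')\le r^{-t-1}\E(\R^d)<\infty .$$
On the other hand,
$$c\,V^\mu_{s,t}(z')\le P^\mu_{s,t}(z')=\int\frac{(x-z)\cdot F(x)}{(r^2+|x-z|^2)^{(t+1)/2}}\,d\mu(x),$$
and \eqref{localineq} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wolff}(1)]
Assume $N=\|R_s\mu\|_p<\infty$. Let $\gamma=sp/(p+1)$ and $p'=p/(p-1)$. Then
$$\frac\gamma{p'}=2\gamma-s=s\,\frac{p-1}{p+1}<t_s,$$
the inequality being our hypothesis on $p$. Fix an admissible $t>2\gamma-s$. For $r_0>0$ let
$$M=\sup_{r\ge r_0}r^{-\gamma}\mu(B(z,r))<\infty .$$
Let $r\ge r_0$. We have $\E(B(z,r))\ge(2r)^{1-s}\mu(B(z,r))^2$. Hence \eqref{localineq} and H\"older's inequality give
\begin{align*}
r^{-s-t}\mu(B(z,r))^2&\le CN\sum_{j\ge0}(2^jr)^{-t}\mu(B(z,2^jr))^{1/p'}\\
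&\le CN M^{1/p'}\,r^{2\gamma-s-t}.
\end{align*}
Taking the supremum in $r$ we find $M^2\le CNM^{1/p'}$, that is, $M^{p+1}\le CN^p$. The constant does not depend on $r_0$ or on $d$.
\end{proof}

\section{Relationship between the Riesz transform and the Wolff energy}\label{secwolff}

This section contains the proof of Theorem \ref{wolff}(2). Implicit constants may depend on $s$, $q$ and $d$. Both sides of the inequality are homogeneous of degree three in $\mu$, and $\|R_s\mu\|_2>0$ for $\mu\ne0$ by \eqref{virial}. So we may assume $\|R_s\mu\|_2=1$. Let $f$ be given by Lemma \ref{local} with $p=2$. For a dyadic cube $Q$ put
$$u_Q=\frac{\mu(Q)}{\ell(Q)^{2s/3}},\qquad h_Q=\frac1{\ell(Q)^{s/3}}\int_Qf\,d\mu,\qquad H_Q=\frac1{\ell(Q)^{s/3}}\int_{3Q}f\,d\mu .$$
Thus $w_Q=u_Q^3$, and $H_Q$ is the sum of $h_{Q'}$ over the $3^d$ dyadic cubes $Q'$ that form $3Q$. By part (1) and the Cauchy--Schwarz inequality,
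\begin{equation}\label{bounded}
u_Q\lesssim1,\qquad h_Q\le u_Q^{1/2}\lesssim1,\qquad H_Q\lesssim1 .
\end{equation}

\begin{lemma}\label{hedberg}
For every $k>2$ we have $\sum_QH_Q^k\le C(s,d,k)$.
\end{lemma}

\begin{proof}
We use Hedberg's splitting \cite{he}. It is enough to treat $h_Q$. Let $f_Q$ be the $\mu$-average of $f$ on $Q$, and let $Mf$ be the dyadic maximal function with respect to $\mu$. Then
$$\sum_Qh_Q^k=\int\sum_{Q\ni x}a_Q\,d\mu(x),\qquad a_Q=\ell(Q)^{-ks/3}\mu(Q)^{k-1}f_Q^k .$$
For $x\in Q$ we have $f_Q\le Mf(x)$ and $f_Q\le\mu(Q)^{-1/2}$. Together with $\mu(Q)\lesssim\ell(Q)^{2s/3}$ these give
$$a_Q\lesssim\min\big\{\ell(Q)^{(k-2)s/3}Mf(x)^k,\ \ell(Q)^{-2s/3}\big\}.$$
Use the first bound when $\ell(Q)^{s/3}Mf(x)\le1$ and the second otherwise. Summing two geometric series, $\sum_{Q\ni x}a_Q\lesssim Mf(x)^2$. The lemma follows from $\|Mf\|_{L^2(\mu)}\le2$.
\end{proof}

Let $k=(3q-2)/2$. Since $q>2$, we have $k>2$. Since $q>q_s$, there is an admissible $t>s/3$ with $q>(2t+2)/(3t-s)$. The last inequality is equivalent to $(t-s/3)k>1+s/3$. Choose $\eta$ with
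\begin{equation}\label{eta}
0<\eta<t-\frac s3,\qquad \eta k>1+\frac s3 .
\end{equation}
Let $Q^j$ be the dyadic ancestor of $Q$ with side length $2^j\ell(Q)$. Applying \eqref{localineq} to a ball of radius $\sqrt d\,\ell(Q)$ concentric with $Q$, we obtain
\begin{equation}\label{cube}
u_Q^2\lesssim\frac{\E(Q)}{\ell(Q)^{1+s/3}}\lesssim\sum_{j\ge0}2^{-j(t-s/3)}H_{Q^j}.
\end{equation}

We use \eqref{cube} twice. First, by H\"older's inequality,
\begin{equation}\label{first}
u_Q^{2k}\lesssim\sum_{j\ge0}2^{-j\eta k}H_{Q^j}^k .
\end{equation}
Second, \eqref{bounded} and \eqref{cube} show that $\E(S)\lesssim\ell(S)^{1+s/3}$ for every dyadic cube $S$. Therefore
\begin{equation}\label{second}
\sum_{Q:\,Q^j=S}u_Q^2\lesssim\sum_{Q:\,Q^j=S}\frac{\E(Q)}{\ell(Q)^{1+s/3}}\le2^{j(1+s/3)}\frac{\E(S)}{\ell(S)^{1+s/3}}\lesssim2^{j(1+s/3)} .
\end{equation}
As $3q=2+2k$, estimates \eqref{first} and \eqref{second} yield
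$$\sum_Qw_Q^{\,q}=\sum_Qu_Q^2\,u_Q^{2k}\lesssim\sum_{j\ge0}2^{-j(\eta k-1-s/3)}\sum_SH_S^k .$$
This is bounded, by \eqref{eta} and Lemma \ref{hedberg}. Theorem \ref{wolff} is proved.

\section{Reflectionless measures}\label{secrefl}

Write $B_R=B(0,R)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Fix a $1$-Lipschitz function $\chi$ with $1_{B_1}\le\chi\le1_{B_2}$, and put $\chi_R(x)=\chi(x/R)$. Let $\mu$ satisfy $\mu(B(x,r))\le Cr^s$. Following \cite{jn}, we call $\mu$ \emph{reflectionless} if
\begin{equation}\label{refl}
\lim_{R\to\infty}\iint K_s(x-y)\big(\varphi(x)\chi_R(y)-\varphi(y)\chi_R(x)\big)\,d\mu(x)\,d\mu(y)=0
\end{equation}
for every compactly supported Lipschitz function $\varphi$ with $\int\varphi\,d\mu=0$. We do not need to assume that the Riesz transform is bounded in $L^2(\mu)$.

\begin{proof}[Proof of Theorem \ref{liouville}]
Suppose that (1) holds and that $\mu\ne0$. Increasing $t$, we may assume that it is admissible. Restricting the integral in (1) to $B_R\times B_R$ we get
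\begin{equation}\label{mass}
\mu(B_R)\le CR^\gamma\quad(R\ge1),\qquad\gamma=\frac{s+t}2<s .
\end{equation}
Together with the growth condition, this shows that
$$\Lambda(\varphi)=\iint K_s(x-y)\big(\varphi(x)-\varphi(y)\big)\,d\mu(x)\,d\mu(y)$$
converges absolutely for every compactly supported Lipschitz $\varphi$, and equals the limit in \eqref{refl}. Hence $\Lambda(\varphi)=v\int\varphi\,d\mu$ for a fixed vector $v\in\R^d$.

We claim that $v=0$. For $R\ge1$ and $x\in B_{2R}$ we have $\mu(B(x,r))\le C\min\{r^s,(R+r)^\gamma\}$. Therefore
$$\int\min\Big\{1,\frac{|x-y|}R\Big\}\frac{d\mu(y)}{|x-y|^s}\le C\big(R^{\gamma/s-1}+R^{\gamma-s}\big).$$
It follows that $|v|\,\mu(B_R)\le|\Lambda(\chi_R)|=o(\mu(B_{2R}))$ as $R\to\infty$. By \eqref{mass} there are arbitrarily large $R$ with $\mu(B_{2R})\le2^s\mu(B_R)$, and the claim follows.

Now let $X(x)=x\langle x\rangle^{-t-1}$ and $X_R=\chi_RX$. Uniformly in $R\ge1$ we have $|X_R(x)|\le\langle x\rangle^{-t}$ and $|\nabla X_R(x)|\le C\langle x\rangle^{-t-1}$. Treating separately the cases $|x-y|\le\langle x\rangle/2$ and $|x-y|>\langle x\rangle/2$, we deduce
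$$|X_R(x)-X_R(y)|\le C\,|x-y|\,\langle x\rangle^{-t-1}\qquad\text{for }|x|\le|y| .$$
Apply $\Lambda=0$ to the components of $X_R$ and let $R\to\infty$. By (1) and dominated convergence,
$$\iint\big(X(x)-X(y)\big)\cdot K_s(x-y)\,d\mu(x)\,d\mu(y)=0 .$$
Let $\mu'$ be the image of $\mu$ under $x\mapsto(x,1)\in\R^{d+1}$. By \eqref{identity}, the last equation says that $\I_{t+1}(\mu')=\J_{t+1}(\mu')$. But $0<\I_{t+1}(\mu')<\infty$, which contradicts \eqref{admissible}.

It remains to show that (2) implies (1). Choose $t$ with $(s+2\kappa)/3<t<t_s$, and let $\mu_R=\mu\lfloor B_R$ for $R\ge1$. Since $\mu(B_R)^3\le CR^{2s}\W_s(\mu_R)$, we have
$$\mu(B_R)\le CR^{\gamma_0},\qquad\gamma_0=\frac{2s+\kappa}3<\frac{s+t}2<s-1 .$$
By the Cauchy--Schwarz inequality,
\begin{align*}
\E(B_R)&\le C\int\!\!\int_0^{4R}\frac{\mu_R(B(x,r))}{r^s}\,dr\,d\mu_R(x)\\
&\le CR\,\mu(B_R)^{1/2}\,\W_s(\mu_R)^{1/2}\le CR^{2\gamma_0-s+1}.
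\end{align*}
Since $\gamma_0<s-1$, the integral of $|x-y|^{1-s}$ over $B_R\times(\R^d\setminus B_{2R})$ obeys the same bound. Hence the integral in (1) is at most
$$C\sum_{j\ge0}2^{-j(t+1)}\,2^{j(2\gamma_0-s+1)},$$
which is finite because $2\gamma_0<s+t$.
\end{proof}

\appendix
\section{Proofs of Propositions \ref{positivity} and \ref{sharp}}

We begin with two lemmas on the real line. Both use the beta integral
\begin{equation}\label{beta}
\int_\R\frac{e^{z\tau}}{\cosh^m\tau}\,d\tau=\frac{2^{m-1}}{\Gamma(m)}\,\Gamma\Big(\frac{m+z}2\Big)\Gamma\Big(\frac{m-z}2\Big),\qquad|\operatorname{Re}z|<m .
\end{equation}
Taking $z$ purely imaginary, we see that $\cosh^{-m}$ has a positive Fourier transform for every $m>0$.

\begin{lemma}\label{jensen}
Let $1\le b<m$, and let $\nu$ be a finite, even, positive measure on $\R$ with $\widehat\nu\ge0$. Then
$$m\int\frac{\sinh(b\sigma)\tanh\sigma}{\cosh^m\sigma}\,d\nu(\sigma)\le2b\int\frac{\cosh(b\sigma)}{\cosh^m\sigma}\,d\nu(\sigma).$$
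\end{lemma}

\begin{proof}
We may assume that the integral on the right equals $1$. Since $\nu$ is even,
$$d\pi(\sigma)=e^{b\sigma}\cosh^{-m}\sigma\,d\nu(\sigma)$$
is a probability measure, and the integral on the left equals $\int\tanh\sigma\,d\pi$. This number lies in $[0,1)$, so we can write it as $\tanh h$ with $h\ge0$. We have to show that $m\tanh h\le2b$, and we may assume $h>0$.

Let $g=\cosh^{b-m}$. The function $g*\nu$ has a non-negative, integrable Fourier transform, so it attains its maximum at the origin. Also $\cosh^b\sigma\le\cosh(b\sigma)$, by convexity of $u\mapsto u^b$. Hence
\begin{equation}\label{translate}
\int g(\sigma-h)\,d\nu(\sigma)\le\int g\,d\nu\le1 .
\end{equation}
With $T=\tanh\sigma$ we have
$$\cosh(\sigma-h)=(\cosh h-T\sinh h)\cosh\sigma,\qquad e^\sigma=(1+T)\cosh\sigma .$$
So \eqref{translate} reads
$$\int G(\tanh\sigma)\,d\pi(\sigma)\le1,\qquad G(T)=(\cosh h-T\sinh h)^{-(m-b)}(1+T)^{-b}.$$
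The function $G$ is logarithmically convex on $(-1,1)$, and hence convex. Jensen's inequality gives
$$1\ge G(\tanh h)=e^{-bh}\cosh^mh .$$
Finally, since $\tanh$ is concave on $[0,\infty)$,
\[
bh\ge m\log\cosh h=m\int_0^h\tanh u\,du\ge\frac{mh}2\tanh h .\qedhere
\]
\end{proof}

\begin{lemma}\label{phase}
If $0<\beta\le2$ and $m>\beta$, then the derivative of $\sinh(\beta\tau)\cosh^{-m}\tau$ is a positive definite function.
\end{lemma}

\begin{proof}
The derivative is an even Schwartz function. Integrating by parts and using \eqref{beta}, its Fourier transform at $\xi>0$ is
$$\xi\int_\R\frac{\sinh(\beta\tau)\sin(\xi\tau)}{\cosh^m\tau}\,d\tau=\frac{2^{m-1}\xi}{\Gamma(m)}\operatorname{Im}\big(\Gamma(\zeta+\beta)\overline{\Gamma(\zeta)}\big),\qquad\zeta=\frac{m-\beta+i\xi}2 .$$
Let $\psi=\Gamma'/\Gamma$. An argument of $\Gamma(\zeta+\beta)\overline{\Gamma(\zeta)}$ is
$$\phi(\beta)=\int_0^\beta\operatorname{Im}\psi(\zeta+u)\,du .$$
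The integrand equals $\sum_{n\ge0}\operatorname{Im}\zeta/|\zeta+u+n|^2$, which is positive. Thus
$$0<\phi(\beta)\le\phi(2)=\arg\zeta+\arg(\zeta+1)<\pi,$$
and the Fourier transform is non-negative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{positivity}]
By monotone convergence we may assume that $\mu$ has compact support not containing the origin. For $x,y\ne0$ put
$$\sigma=\frac12\log\frac{|y|}{|x|},\qquad c=\frac{x\cdot y}{|x||y|},\qquad\omega=\frac{|y|^2-|x|^2}{|x-y|^2},$$
and let $d\Pi=(|x||y|)^{-b/2}|x-y|^{-A}\,d\mu(x)\,d\mu(y)$. Since $|x|^{-b}=(|x||y|)^{-b/2}e^{b\sigma}$,
\begin{equation}\label{Pi}
\I_b(\mu)=\int\cosh(b\sigma)\,d\Pi,\qquad\J_b(\mu)=\int\omega\sinh(b\sigma)\,d\Pi .
\end{equation}

\emph{Part} (i). Let $w=(1+c)/2\in[0,1]$. Then
$$|x-y|^2=4|x||y|(\cosh^2\sigma-w),\qquad\omega=\frac{\sinh\sigma\cosh\sigma}{\cosh^2\sigma-w}.$$
Put $m_j=A+2j$. For $x\ne y$, the binomial series and its derivative in $\sigma$ give
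\begin{align*}
(\cosh^2\sigma-w)^{-A/2}&=\sum_{j\ge0}\lambda_j\,w^j\cosh^{-m_j}\sigma,\\
\omega\,(\cosh^2\sigma-w)^{-A/2}&=\frac1A\sum_{j\ge0}\lambda_j\,w^j\,m_j\tanh\sigma\,\cosh^{-m_j}\sigma,
\end{align*}
with coefficients $\lambda_j>0$. Let $\nu_j$ be the image under $(x,y)\mapsto\sigma$ of the measure
$$2^{-A}\lambda_j\,w^j\,(|x||y|)^{-(A+b)/2}\,d\mu(x)\,d\mu(y).$$
It is finite, even and positive. Moreover $w=e(x)\cdot e(y)$, where $e(x)=2^{-1/2}(1,x/|x|)$. Therefore
$$\widehat{\nu_j}(\xi)=2^{-A}\lambda_j\,\Big|\int e(x)^{\otimes j}\,|x|^{(i\xi-A-b)/2}\,d\mu(x)\Big|^2\ge0 .$$
By \eqref{Pi} and Tonelli's theorem,
$$\I_b(\mu)=\sum_j\int\frac{\cosh(b\sigma)}{\cosh^{m_j}\sigma}\,d\nu_j,\qquad\J_b(\mu)=\frac1A\sum_jm_j\int\frac{\sinh(b\sigma)\tanh\sigma}{\cosh^{m_j}\sigma}\,d\nu_j .$$
As $m_j\ge A>b$, Lemma \ref{jensen} applies to each term and proves (i).

\emph{Part} (ii). Put $\tau=2\sigma$, $a=A/2$ and $\beta=b/2$. Then
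\begin{equation}\label{tau}
|x-y|^2=2|x||y|(\cosh\tau-c),\qquad\omega=\frac{\sinh\tau}{\cosh\tau-c}.
\end{equation}
For $0<\rho\le1$ let
$$D(\rho)=\iint\frac{\partial}{\partial\tau}\Big[\frac{\sinh(\beta\tau)}{(\cosh\tau-\rho c)^a}\Big]\,\frac{d\mu(x)\,d\mu(y)}{(|x||y|)^{a+\beta}} .$$
By \eqref{Pi} and \eqref{tau}, $D(1)=2^a\big(\beta\,\I_b(\mu)-a\,\J_b(\mu)\big)$. Both terms are finite by (i), and $\cosh\tau-\rho c\ge\rho(\cosh\tau-c)$. So $D(\rho)\to D(1)$ as $\rho\to1$, by dominated convergence.

For $\rho<1$ the derivative in $D(\rho)$ is the sum of a uniformly convergent series, with positive coefficients, of the kernels
$$c^j\,\frac{d}{d\tau}\big[\sinh(\beta\tau)\cosh^{-a-j}\tau\big],\qquad j\ge0 .$$
The first factor is a positive definite kernel in $(x,y)$, and so is the second, by Lemma \ref{phase}. Their product is positive definite by Schur's theorem. Thus $D(\rho)\ge0$, and (ii) follows.

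\emph{Part} (iii). Let $4<b\le(A+4)/2$. In this part the constants depend only on $A$. Applying (ii) with exponent $4$ to the measure $|x|^{-(b-4)/2}\mu$, we obtain
\begin{equation}\label{four}
\int\omega\sinh(4\sigma)\,d\Pi\le\frac4A\int\cosh(4\sigma)\,d\Pi\le\frac4A\,\I_b(\mu).
\end{equation}
Let $v_i=2^{-i(A+b)/2}\mu(\{2^i\le|x|<2^{i+1}\})$. Pairs of points in the same annulus show that $\sum_iv_i^2\le C\,\I_b(\mu)$. For $M\ge2$ and $|\sigma|>M$ we have $|\omega|\le2$ and $|x-y|\ge\frac12\max\{|x|,|y|\}$. Hence
\begin{align*}
\int_{|\sigma|>M}\omega\sinh(b\sigma)\,d\Pi&\le C\sum_{|i-j|\ge M}2^{-|i-j|(A-b)/2}\,v_iv_j\\
&\le C\,2^{-M(A-4)/4}\,\I_b(\mu).
\end{align*}
Let $\delta=\frac13(1-4/A)$. Fix $M$ so that the last expression is at most $\delta\,\I_b(\mu)$. Then fix $b$ so close to $4$ that $\sinh(b\sigma)\le(1+\delta)\sinh(4\sigma)$ for $0\le\sigma\le M$. Since $\omega$ and $\sigma$ have the same sign, \eqref{four} gives
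\[
\J_b(\mu)\le\Big((1+\delta)\frac4A+\delta\Big)\I_b(\mu)\le(1-\delta)\,\I_b(\mu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
With the notation of \eqref{tau},
$$\I_b(\mu)-\J_b(\mu)=2^{-a}\iint\Phi(\tau,c)\,\frac{d\mu(x)\,d\mu(y)}{(|x||y|)^{a+\beta}},$$
where
$$\Phi(\tau,c)=\frac{\cosh((\beta-1)\tau)-c\cosh(\beta\tau)}{(\cosh\tau-c)^{a+1}} .$$
Fix $h>0$ so small that $(1+e^h)/2<e^{(1/2+\delta)h}$. The quotient $(\cosh h-c)/(1-c)$ equals $(1+e^h)/2$ at $c=e^{-h}$. So we can fix $c_0\in(e^{-h},1)$ with
$$L:=\frac{\cosh h-c_0}{1-c_0}<e^{(1/2+\delta)h}.$$
For large $\beta$ the numerator of $\Phi(h,c_0)$ is at most $-\frac14(c_0-e^{-h})e^{\beta h}$. Also $\Phi(0,c_0)=(1-c_0)^{-a}$. Therefore
$$\frac{\Phi(h,c_0)}{\Phi(0,c_0)}\le-\frac{c_0-e^{-h}}{4(\cosh h-c_0)}\,e^{\beta h}L^{-a}.$$
Since $\beta\ge(\frac12+\delta)a$, the right side is less than $-1$ once $A\ge A_0(\delta)$.

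Fix such $A$ and $b$. Let $\sigma_N$ be the uniform probability measure on the sphere
$$\{(\sqrt{c_0},\sqrt{1-c_0}\,e):e\in S^N\}\subset\R^{N+2}.$$
Let $\sigma_N'$ be its image under $x\mapsto e^hx$, and put $\mu_N=\sigma_N+e^{(a+\beta)h}\sigma_N'$. For any two of these spheres, $c=c_0+(1-c_0)u$, where $u$ has density proportional to $(1-u^2)^{N/2-1}$ on $[-1,1]$. Thus $\I_b(\mu_N)<\infty$ for $N>A$. As $N\to\infty$, the variable $u$ tends to $0$ in probability, and the mean of $(1-u)^{-a}$ is
$$\frac{\int_{-1}^1(1+u)^a(1-u^2)^{N/2-1-a}\,du}{\int_{-1}^1(1-u^2)^{N/2-1}\,du}\longrightarrow1 .$$
The function $\Phi(h,\cdot)$ is continuous on $[-1,1]$. Consequently
$$2^a\big(\I_b(\mu_N)-\J_b(\mu_N)\big)\longrightarrow2\Phi(0,c_0)+2\Phi(h,c_0)<0,$$
and $\mu_N$ has the required property for large $N$.
\end{proof}

\end{document}
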